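# A finitely generated malnormal subgroup of a hyperbolic group that is not quasiconvex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented C′(1/6) group containing a finitely generated free subgroup that is malnormal but not quasiconvex. This answers Swarup's question in the negative. The subgroup also has geometric height one in the sense of Dahmani and Mj. The example shows that a logarithmic overlap criterion for quasiconvexity is sharp.

## 1. Introduction

The *height* of $H\le G$ is the largest number of distinct cosets $g_iH$ with $\bigcap g_iHg_i^{-1}$ infinite. Quasiconvex subgroups of hyperbolic groups have finite height [GMRS]. Swarup asked whether the converse holds for finitely generated subgroups [Be], [DM, Question 1.1]. In January 2026 this was still recorded as open, even for malnormal subgroups [DMT]. The closest previous results are the following.

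* Mitra [Mi] gave a positive answer for the edge group of a splitting with hyperbolic vertex groups in which the edge group is quasiconvex. Pal [Pa] proved a relative version.
* Das and Mj [DaM] gave an *infinitely generated* counterexample.
* Dahmani and Mj [DM] gave a general partial answer. By their main theorem, $H$ is quasiconvex if (1) it has finite *geometric* height, with finitely many orbits of intersections, (2) the intersections of its conjugates are coarsely hyperbolically embedded, level by level, and (3) these intersections are coarsely connected. Conversely, quasiconvex subgroups satisfy a saturated version of these conditions.

We settle the question. Write $H^{+\Delta}$ for the $\Delta$-neighbourhood of $H$.

**Theorem A.** *There are a torsion-free hyperbolic group $G$, given by a finite C′(1/6) presentation, and a finitely generated free subgroup $H\le G$ that is malnormal and not quasiconvex. Moreover, for some $C$,*
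$$\operatorname{diam}\big(H^{+\Delta}\cap (gH)^{+\Delta}\big)\le 2\Delta+C\log(\Delta+2)\qquad(g\notin H,\ \Delta\ge0).\tag{1}$$

Geometric height counts only intersections of diameter at least $10\Delta$, and by (1) these are uniformly bounded. So $H$ has geometric height one and satisfies the first and third conditions of Dahmani and Mj. Their second condition therefore cannot be dropped.

The relative form of Swarup's question fails too, for any peripheral group $P$. Indeed, in $G*P$ the subgroup $H$ is malnormal, meets conjugates of $P$ trivially, and is not relatively quasiconvex.

A single condition does characterize quasiconvexity. Let $\operatorname{hull}(gH)$ be the union of all geodesics between points of $gH$. Let $\operatorname{ov}_n(t)$ be the supremum of the lengths of geodesics that lie in $\operatorname{hull}(gH)\cap(gH)^{+t}$ for $n$ distinct cosets $gH$, with $\sup\emptyset=0$.

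**Theorem B.** *A subgroup of a hyperbolic group is quasiconvex if and only if $\operatorname{ov}_n(t)=o(\log t)$ for some $n$. This is sharp: the subgroup in Theorem A has $\operatorname{ov}_2(t)=O(\log t)$.*

The equivalence is elementary, and the substance of Theorem B is its sharpness. We do not treat the mapping class group and $\mathrm{Out}(F_n)$ cases of [DM].

**Outline.** The group $H$ is the fundamental group of an infinite chain of finite complexes $Y_k$. Each $Y_k$ collapses to a graph $\Gamma_k$ and contains a computation that writes $\Gamma_{k+1}$. We colour the edges so that no long path occurs twice, and present $G$ by the coloured 2-cells. The colours are constant along certain walls, which gives small cancellation. The computation in $Y_k$ has too little time to inspect $Y_{k+1}$, so it checks the colouring one coordinate at a time.

We borrow the long relators of Rips [Ri], the walls of Wise [Wi], the random labellings of Gromov and Osajda [Gr, Osa], and the idea of a self-reproducing computation [Gá, DRS].

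## 2. Preliminaries

We use three known results.

**(F1)** A group with a finite C′(1/6) presentation without proper powers is torsion-free, hyperbolic, and virtually compact special [LS, Wi, Ag].

**(F2)** Let $Q$ be hyperbolic and virtually compact special. Then $Q$ has a faithful representation over $\mathbb Z$. Every quasiconvex $W\le Q$ is separable, and some finite-index $Q'\le Q$ retracts onto $W\cap Q'$ [HW].

**(F3)** Let $Q$ be as in (F2), and let $\{W_i\}$ be a finite malnormal family of infinite quasiconvex subgroups. There are finite-index $\dot W_i\lhd W_i$ with the following property. For any choice of $N_i\in\{1,\dot W_i\}$, the group $Q/\langle\langle \bigcup N_i\rangle\rangle$ is hyperbolic and virtually compact special, and each $W_i/N_i$ embeds in it quasiconvexly. This combines [Bo, Theorem 7.11], Dehn filling [Osi], and the form of the Malnormal Special Quotient Theorem in [AGM], which allows the $W_i/N_i$ to be hyperbolic virtually special groups.

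A directed labelled graph is *folded* if no two edges with the same label share an initial vertex or share a terminal vertex. Let $X$ be the complex of a presentation as in (F1), with all relators longer than 6. Let $Z\to X$ be a combinatorial map, where $Z$ has folded 1-skeleton. Call $Z$ *full* if every path in $Z$ that reads at least one sixth of a cyclic relator is the corresponding arc of a 2-cell of $Z$.

**Lemma 1.** *Let $Z,Z'$ be connected and full.*

(a) *The 1-skeleton of $\widetilde Z$ embeds in that of $\widetilde X$, with convex image. In particular $\pi_1Z\to\pi_1X$ is injective.*

(b) *Take any such embeddings of $\widetilde Z$ and $\widetilde Z'$. Let $x,y\in\widetilde Z$ be vertices within distance $t$ of $\widetilde Z'$. Put $D=d(x,y)$ and $D'=D/(28t+28)$. If $D'$ exceeds all relator lengths, then $\widetilde Z\cap\widetilde Z'$ contains a geodesic of length at least $D'$ starting within $D$ of $x$.*

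*Proof.* (a) A shortest path $p$ in $\widetilde Z$ never reads more than half of a relator. Greendlinger's lemma gives injectivity.

Let $\gamma$ be a geodesic of $\widetilde X$ with the same endpoints as $p$. A reduced diagram between $p$ and $\gamma$ has at most two shells or spurs, so it is a ladder running between their endpoints [MW, Theorem 9.4]. Each of its cells has at most two pieces and at most half of its boundary on $\gamma$. It therefore has an arc longer than one sixth on $p$, and so lies in $\widetilde Z$. Thus $\gamma\subset\widetilde Z$.

(b) Join $x$ and $y$ to $\widetilde Z'$ by paths of length at most $t$. Complete these to a quadrilateral with paths $p\subset\widetilde Z$ and $p'\subset\widetilde Z'$. Choose $p$, $p'$ and a disc diagram to minimize first the area and then the number of edges.

Mark the at most $2t+2$ vertices of the short sides. No unmarked vertex has valence one. Erase the unmarked vertices of valence two, and call the resulting edges *arcs*. Every arc on a cell is shorter than one sixth of that cell. For arcs of $p$ or $p'$ this holds because otherwise fullness would let us remove the cell.

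The numbers $V,E,F$ of vertices, arcs and cells thus satisfy
$$V-E+F=1,\qquad 7F\le2E,\qquad 3V\le2E+4t+4.$$
Hence $E<28t+28$. On an embedded path from $x$ to $y$ in the diagram, take the first arc whose endpoints are at least $D'$ apart in $\widetilde X$. It starts within $D$ of $x$ and lies on no cell. So it separates $x$ from $y$, and both $p$ and $p'$ traverse it. Now apply convexity. ∎

## 3. A machine that grows a graph

A *rule* over a finite alphabet $B$ is a pair $(u,b)$, where $b\in B$ and $u$ is a nonempty, possibly unreduced, word in $B^{\pm1}$. It is declared to be either an *edge rule* or a *vertex rule*. An *occurrence* in a graph is a rule together with a path labelled by its word $u$.

A finite folded graph $M$ is *derived* from a subgraph $\Sigma$ if it is obtained by adding edges one at a time, these edges being in bijection with **all** occurrences in $M$, subject to the following conditions.

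* The path of an occurrence is present before its edge is added.
* That edge has label $b$ and starts where the path starts.
* For an edge rule it ends where the path ends. For a vertex rule it ends at a new vertex.

Fix a universal Turing machine $\mathcal U$, with polynomial overhead, whose tape is the quadrant $\mathbb N^2$ of columns and rows. Besides working symbols, each square holds one *data symbol*:

> blank, start, left, right, park₁, park₂, park₃, finish, 0, 1.

The machine starts with a binary program $\pi$ in row 0 and a mark in column $m-1$. It runs $\pi$ on input $(\pi,m)$, writes the array of data symbols that $\pi$ outputs, and halts.

Fix an integer $R>8$, depending only on $\mathcal U$ and specified at the end of §6. Put $r=3R$ and $[m]=\{0,\dots,m-1\}$. For even $m$ we describe a graph $M(m,\pi)$ on the vertex set $[m]^r$. Its alphabet $B$ and its finite set of rules do not depend on $m$ or $\pi$.

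**Grid edges.** The *type* of $i\in[m]$ records its parity, whether $i=0$, whether $i=m-1$, and the $i$-th bit of $\pi$ (or a blank). The type of a vertex is the tuple of the types of its coordinates. There is an edge $v\to v+e_j$ labelled by $j$ and the types of both ends. Let $\Sigma(m,\pi)$ be the union of the coordinate axes. An edge's label tells whether it lies in $\Sigma$; call such labels *axis labels*.

Treat the other vertices $w$ in order of coordinate sum. Let $j<i$ be the first two indices with $w_j,w_i\ne0$. A vertex rule produces the edge $w-e_j\to w$ from the path
$$w-e_j,\quad w-e_j-e_i,\quad w-e_i.$$
For every $l\neq j$ with $w_l\ne0$, an edge rule then produces $w-e_l\to w$ from the path
$$w-e_l,\quad w-e_l-e_j,\quad w-e_j,\quad w.$$
The labels on these paths determine the type of $w$. Hence they determine the new label and whether the path has the required form.

**State loops.** Order $[m]^R$ recursively, listing $[m]^{R-1}$ alternately forwards and backwards as the last coordinate increases. Consecutive points are adjacent. The steps to the successor and predecessor, or their absence, are determined by the type. The point numbered $m^i-1$ is $(m-1)e_i$.

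With $S=m^R$, this identifies $[m]^r$ with the set $[S]^3$ of triples (column, row, time). At each vertex put a loop labelled by the contents of that square at that time, including the state of the head if present. At time 0 this label is determined by the type. At later times it is determined by at most five loops at the previous time. So edge rules produce these loops, using closed paths that visit the relevant loops.

**Pointers.** These edges lie in the last time layer and have labels $\mu,\nu_i,o_i$ for $i=1,2,3$. Edge rules produce them at the square $(p,n)$ according to its data symbol.

* On *start*, add a $\mu$-loop.
* Suppose there is a $\mu$-edge $(p,n-1)\to(p',n-1)$. On *left* or *right*, add a $\mu$-edge to $(p'-1,n)$ or $(p'+1,n)$ respectively. On *park*$_i$, add a $\nu_i$-edge to $(p',n)$.
* Suppose there is a $\nu_i$-edge $(p,n-1)\to(p',n-1)$. Add an edge to $(p',n)$, labelled $o_i$ on *finish* and $\nu_i$ otherwise.

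By prefixing a backtrack chosen according to the type, we arrange that **the word of every rule begins with a grid label or its inverse**.

**Drawing a graph.** Let $\Theta$ be a folded graph over $\{o_1,o_2,o_3\}$ with $O(m^3)$ edges, whose vertices are column numbers of size $O(m^4)$. An *array for* $\Theta$ is made as follows.

Treat the edges one after another in successive rows. For an $o_i$-edge $p\to p'$, write in column $p$ the symbol *start*, then $|p-p'|$ moves towards $p'$, then *park*$_i$. This takes $O(m^7)$ rows. Write *finish* in row $m^8-1$ of every vertex column. In the $K$ preceding rows, where $K$ is a constant, arbitrary bits may be written. The resulting pointers depend neither on these bits nor on $K$.

Give each $\nu_i$-edge a *memory* of $K$ data symbols. It is blank on parking, and each step from a $\nu_i$-edge to the next shifts in the symbol read. An $o_i$-edge inherits the memory of its predecessor. All other edges have empty memory. Memories are not part of the labels in $B$.

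The construction gives the following.

**Lemma 2.** *Suppose $m$ is large and $\mathcal U$ halts within $S/2$ steps, having written an array for $\Theta$. Then:*

(a) *$M(m,\pi)$ is folded and derived from $\Sigma(m,\pi)$.*

(b) *The memory of each new edge is a fixed function of its rule and the memories along the occurrence.*

(c) *The $o$-edges form a copy of $\Theta$. The memory of each is the string of $K$ bits written in its initial column.*

(d) *This copy is at distance at least $m-1$ from $\Sigma$.*

For (d), its vertices have one row coordinate and one time coordinate equal to $m-1$, and no edge changes either by more than 1.

## 4. An uncoloured group

Let $s$ be large. Put $s_b=s$ for axis labels and $s_b=10|B|s$ for the other labels. The *copies* of $b\in B$ are the letters $(b,\epsilon,i)$ with $\epsilon\in\{0,1\}$ and $1\le i\le s_b$. Put $\xi(b,\epsilon,i)=\epsilon$, and extend $\xi$ additively to words.

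Let $A$ be the set of all copies, and $A_{\rm ax}$ the set of copies of axis labels. For $a\in A_{\rm ax}$, choose distinct positive words $w_a$ in $o_1,o_2$ of a common length $O(\log s)$. Put $u_a=w_ao_3w_a^{-1}$.

The group $G_0$ has generators $A\cup\{\tau\}$ and relations $U=T$. We call $U$ the *bottom* and $T$ the *top*. Each relation has an associated word $u$ over $B$.

* For each edge rule $(u,b)$ and each copy $a$ of $b$, there is a relation with $T=a$.
* For each vertex rule $(u,b)$, choose a Hamiltonian path in the complete graph on the copies of $b$, using edge-disjoint paths for different rules. Each edge $\{a,a'\}$ of the path gives a relation with $T=aa'^{-1}$.
* For each $a\in A_{\rm ax}$, there is a *transfer* relation with $u=u_a$ and $T=\tau a\tau^{-1}$.

We first give templates for the bottoms, in which $b_\epsilon$ stands for an unspecified copy of $b$ with $\xi=\epsilon$. Give every letter of $u$ the subscript 0. If $u$ begins with $b^{e}$, where $e=\pm1$, put
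$$z=b_1^{e}b_0^{-e},\qquad V=(uu^{-1}z)^3(uu^{-1}z^{-1})^6(uu^{-1}z)^3.$$
Let $P$ be a prime of order $\log^2s$. In the three cases the template for $U$ is, respectively,
$$V^{20P}z^{f}u,\qquad V^{20P}z^{f},\qquad V^{20P}u,$$
where $f\in\{0,\pm1\}$ is chosen so that $\xi(U)=\xi(T)$.

Call the twenty successive subwords $V^P$ *blocks*. The rest of a relator is shorter than a block. So **any cyclic subword comprising one sixth of a relator contains a block**.

**Lemma 3.** *The templates can be filled so that all relators are cyclically reduced and no two-letter word occurs twice among the cyclic relators and their inverses.*

*Proof.* There is no repetition within the tops. The total length of the relators is $O(s\log^3s)$. Fill one position at a time, using only letters used fewer than $\sqrt s$ times so far. This restriction excludes $o(s)$ letters.

Requiring the new letter to differ from its neighbours and to create no repetition excludes $O(\sqrt s)$ more, except next to $\tau^{\pm1}$. There the position needs a copy of $o_1$ or $o_2$, and at most $2|A_{\rm ax}|\le4|B|s$ further candidates out of $10|B|s$ are excluded. So a choice always exists. ∎

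Thus (F1) applies to $G_0$. Let $X_0$ be its presentation complex.

For $M=M(m,\pi)$, let $M^\sharp$ have vertices $(v,x)$ with $x\in\mathbb Z/m$. For every $b$-edge $v\to v'$ and every copy $a$ of $b$, it has $a$-edges $(v,x)\to(v',x+\xi(a))$.

Take $N=2(r+1)$ *channels* $c=1,\dots,N$. Assign each an index $j(c)\in\{0,\dots,r\}$, using every index twice. The *$c$-level* of an edge starting at $(v,x)$ is
$$x+v_{j(c)}\in\mathbb Z/m,\qquad\text{where }v_0=0.$$

**Lemma 4.** *For each relator and channel $c$, the letter positions, excluding those in the top of a transfer relation, can be partitioned into $c$-classes so that:*

1. *Every class meets every block.*
2. *Distinct positions in a class are at cyclic distance at least 5.*
3. *Classes of different channels share at most one position.*
4. *Whenever the relator (for a transfer, its bottom) is read in any $M^\sharp$, the edges of a $c$-class have equal $c$-levels.*

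*Proof.* Index the positions of $V^{20P}$ by $(i,p,\phi)$. Here $i\in[20]$ is the block, $p\in\mathbb Z/P$ is the copy of $V$ within it, and $\phi$ is the position in $V$. Start with the *lines*
$$\{(i,p+ci,\phi):i\in[20]\}.$$
They satisfy 1–3 because $P$ is a large prime. They satisfy 4 because $V$ always reads a closed path in $M^\sharp$.

The word $V$ traverses every edge of $u$ at every $x$-offset from $-3$ to $3$. The remaining edges of $U$ lie over edges of $u$, with offsets in $[-1,1]$. The top edges of a rule relation start over the initial vertex of $u$, also with offsets in $[-1,1]$. In that case the first edge of $u$ is a grid edge of known direction at this vertex.

Consequently, for each remaining position and each $c$, some fixed $\phi$ always has the same $c$-level. Add the position to a $c$-line with this $\phi$. There are $O(\log s)$ additions, and a line meets at most 20 lines of any channel. So we can use pairwise disjoint lines that avoid the first and last copies of $V$. Properties 1–4 persist. ∎

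## 5. Walls and finite quotients

A *$c$-wall* is an equivalence class of non-$\tau$ edges of $\widetilde X_0$, for the relation generated by lying in one $c$-class of a 2-cell. Walls of different channels are regarded as distinct. There are finitely many orbits of walls, and each stabilizer acts cocompactly on its wall.

**Lemma 5.**

(a) *Walls and their stabilizers are quasiconvex. The stabilizers of distinct walls intersect trivially.*

(b) *There is $C_1$ such that, for any channels $c\ne c'$, every finite set $E$ of non-$\tau$ edges meets at least $|E|/C_1$ walls of one of these two channels.*

*Proof.* (a) Form the bipartite graph whose vertices are the letters of $A$ and the $c$-classes, with an edge for each position in a class. Take the universal cover of a component. Replace each letter vertex by a *wall edge* and each class vertex by its 2-cell, and glue as the tree prescribes. This gives a simply connected tree of cells $\mathcal C$, whose wall edges map onto a wall. By Lemmas 3 and 4 its 1-skeleton is folded.

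By Lemma 4(2), every reduced path of length three in $\mathcal C$ has two consecutive edges on one cell. By Lemma 3, a relator subword of length at least three in $\mathcal C$ therefore runs along the corresponding cell. In particular $\mathcal C$ is full, so it embeds convexly. This proves quasiconvexity.

Suppose a nontrivial element stabilizes two walls, with complexes $\mathcal C$ and $\mathcal C'$. By Lemma 1(b), $\mathcal C\cap\mathcal C'$ contains arbitrarily long geodesics. A long one crosses three consecutive cells of $\mathcal C$, following each for at least three edges. These cells then lie in $\mathcal C'$.

The two edges at which these cells meet each lie on two cells of $\mathcal C'$, so they are wall edges of $\mathcal C'$. The two walls thus have classes in the middle cell that share two positions. By Lemma 4(3) the walls coincide.

(b) For each $t$, the $t$-neighbourhoods of distinct walls intersect in uniformly bounded sets. Indeed, there are finitely many orbits of pairs with nonempty intersection, and each intersection is cocompact under the common stabilizer, which is trivial.

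Fix a vertex $o$. Assign each $e\in E$ to whichever of its $c$-wall and $c'$-wall is farther from $o$, and call that wall $w$. By quasiconvexity, a geodesic from $o$ to $e$ stays uniformly close to both walls after time $d(o,w)$. So this final segment has bounded length, and $e$ is uniformly close to a chosen nearest point of $w$ to $o$. Each wall therefore receives boundedly many edges. ∎

**Lemma 6.** *There are an integral representation $\rho$ of $G_0$ and $\eta>0$ such that the groups $\Lambda_n=\ker(\rho\bmod 2^n)$ satisfy the following for large $n$.*

(a) *Distinct walls meeting a common ball of radius $\eta n$ lie in distinct $\Lambda_n$-orbits.*

(b) *Two distinct edges of $\Lambda_n\backslash\widetilde X_0$ with the same letter lie in the same wall orbit for at most one channel.*

*Proof.* All congruences are modulo $2^n$. If $\sigma$ is a representation of a finite-index subgroup $Q'$, then $(\operatorname{Ind}\sigma)(g)\equiv1$ implies that $g\in Q'$ and $\sigma(g)\equiv1$.

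Let $\rho_0$ be a faithful integral representation of $G_0$. For each representative wall stabilizer $W$, take a retraction $\psi:G'\to W\cap G'$ from (F2). Let $\rho_1$ be the sum of $\rho_0$ and all the $\operatorname{Ind}(\rho_0\psi)$.

We claim that (a) holds for every $\rho$ containing $\rho_1$. If $g\in(W\cap G')\Lambda_n$, then $g\in G'$ and $\rho_0(g)\equiv\rho_0(\psi g)$. The entries of these matrices are at most exponential in $|g|$. So if $|g|/n$ is small, then $g=\psi g\in W$. Using finitely many coset representatives of $W\cap G'$ in $W$, the same conclusion $g\in W$ holds for short $g\in W\Lambda_n$. This gives (a).

For each channel $c$, Lemma 5(a) and (F3) give a hyperbolic virtually compact special quotient $\varphi_c:G_0\to Q_c$. It embeds the $c$-wall stabilizers quasiconvexly and has finite image on all other wall stabilizers.

Consider the stabilizers $W,W'$ of a $c$-wall and of another wall through a common edge. There are finitely many orbits of such pairs. The group $\varphi_c(W)$ is torsion-free and separable, and $\varphi_c(W')$ is finite. So there is a finite-index $G^*\lhd G_0$ such that, for all $c$ and all such pairs,
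$$\varphi_c(WG^*)\cap\varphi_c(W')=1.\tag{2}$$
In particular, $\varphi_c$ kills $W'\cap G^*$ for every wall stabilizer $W'$ of a channel other than $c$.

Let $\rho_2$ be the sum of $\rho_1$ and the permutation representation on $G_0/G^*$. Using (F2) in $Q_c$, and inducing as above, choose an integral representation $\theta_c$ of $Q_c$ such that
$$\theta_c\varphi_c(w)\equiv1\ \Longrightarrow\ \rho_2(w)\equiv1$$
whenever $w$ stabilizes a $c$-wall. Put $\rho=\rho_2\oplus\bigoplus_c\theta_c\varphi_c$.

Suppose $\rho(w)\equiv\rho(w')$, with $w\in W$ and $w'\in W'$ as above. Then $w'\in WG^*$, so $\varphi_c(w')=1$ by (2). Hence $\theta_c\varphi_c(w)\equiv1$, and so $\rho_2(w)\equiv1$. Thus $w\in G^*$, and $\varphi_{c'}(w)=1$ for every $c'\ne c$. It follows that $w\in\Lambda_n$. We have shown $W\Lambda_n\cap W'\Lambda_n=\Lambda_n$, which is (b). ∎

## 6. The colouring and the program

Put
$$m_k=2^k,\qquad n_k=\lfloor k/(\dim\rho)^2\rfloor,\qquad F_k=G_0/\Lambda_{n_k}.$$
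Then $|F_k|\le m_k$, and $F_{k+1}$ maps onto $F_k$. Listing $F_k$ in a fixed order, with repetitions, gives a surjection $y_k:\mathbb Z/m_k\to F_k$.

For now $\pi$ is an arbitrary string. The size estimates below are independent of it.

**Seeds.** Let $\Gamma_k$ have vertices $(v,x,y)\in\Sigma(m_k,\pi)\times\mathbb Z/m_k\times F_k$. For each edge $v\to v'$ of $\Sigma$ and each copy $a$ of its label, there are $a$-edges
$$(v,x,y)\longrightarrow(v',x+\xi(a),ya).\tag{3}$$
This graph has size $O(m_k^3)$.

Encode $\Gamma_{k+1}$ as a folded graph $\Theta_k$. At each vertex of $\Gamma_{k+1}$, now called a *root*, grow a tree reading the words $w_a$. Replace each $a$-edge by an $o_3$-edge between the ends of the two corresponding paths $w_a$. Paths labelled $u_a$ in $\Theta_k$ then correspond exactly to $a$-edges of $\Gamma_{k+1}$.

Place the $i$-th vertex of $\Theta_k$ in one of the columns $im_k,\dots,(i+1)m_k-1$. The first grid coordinate $v_1$ takes every value on these columns. So we can place each root $(v',x',y')$ so that
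$$y_k(v_1)\,\tau=y'\quad\text{in }F_k.\tag{4}$$

Choose $\beta>0$ small and $k_1$ large. Then for $k\ge k_1$ the graph $\Theta_k$ can be drawn as in §3, Lemma 6 applies to $n_{k-1}$, and $L_k=\lfloor\beta k\rfloor$ satisfies
$$1\le L_k\le\eta n_{k-1},\qquad (2|A|+2)^{L_k}\le m_k.$$

**The address graph.** Define a folded graph $\Omega$ as follows. Its *generation* $k\ge k_1$ has vertex set $(\mathbb Z/m_k)^r\times\mathbb Z/m_k\times F_k$. It has the $a$-edges (3) in these cases:

* $a$ is a copy of a grid label of direction $j$, $v$ is arbitrary, and $v'=v+e_j$;
* $a$ is a copy of a state label, $v$ is arbitrary, and $v'=v$;
* $a$ is a copy of the label of a pointer $v\to v'$ in the drawing of $\Theta_k$.

Call a vertex of the form $(v,0,y_k(v_1))$ *marked*. If a root is drawn at $v$, add a $\tau$-edge from the marked vertex over $v$ to the corresponding vertex of $\Gamma_{k+1}$, in generation $k+1$.

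The definition of $\Omega$ does not require running $\mathcal U$. By (4), the coordinate $y$ maps generations $\ge k$ to $\Lambda_{n_k}\backslash\widetilde X_0$, preserving letters.

The *$c$-variable* of a non-$\tau$ edge of generation $k$ is $(k,c,\ell,\omega)$. Here $\ell$ is its $c$-level, and $\omega$ is the $\Lambda_{n_k}$-orbit of $c$-walls containing its image.

A *$k$-trace* is the sequence of $c$-variables, for one channel $c$, along a walk of length $L_k$ in generations $\le k+1$. We put blanks at the $\tau$-edges. For two $k$-traces $(\alpha_t)$ and $(\alpha'_t)$ of the same channel, let
$$I=\{t:\ \alpha_t\text{ has generation }k,\ \ \alpha'_t\text{ has generation}\le k,\ \ \alpha_t\ne\alpha'_t\}.$$
Put $\kappa=1/(5N^2C_1)$. Call the pair a *test* if $|\{\alpha_t:t\in I\}|\ge\kappa L_k$. A function $\chi$ on the variables *passes* the test if $\chi(\alpha_t)\ne\chi(\alpha'_t)$ for some $t\in I$.

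**Lemma 7.** *There is $q$, independent of $\pi$, such that some $\chi:\{\text{variables}\}\to[q]$ passes all tests. One algorithm, given $\pi$ and $k$, computes $\chi$ on generations $\le k$ in time $O(m_k^{c_0})$. The exponent $c_0$ is absolute: it does not depend on $r$, $G_0$, $\rho$ or $q$.*

*Proof.* Write $m=m_k$. There are at most $m$ words of length $L_k$.

Generations $\le k+1$ contain $O(m^8\cdot m^3\cdot m^2)$ pointer edges and $\tau$-edges. A walk through such an edge is determined by the edge, its position in the walk, and the word. So there are $O(m^{15})$ such walks.

For every other walk, the $c$-trace is determined by the word, the generation, the initial value of $y$, and the initial value of $x+v_{j(c)}$. This gives $O(km^3)$ traces. Hence there are $O(m^{30})$ tests, and they can be listed without enumerating $(\mathbb Z/m)^r$.

Suppose $\chi$ is fixed on earlier generations. Choose its values on generation $k$ independently and uniformly. For a given test, join $\alpha_t$ to $\alpha'_t$ for each $t\in I$. Failure means that $\chi$ is constant on every component of this graph. At least $\kappa L_k$ of the random variables lie in components with two or more vertices. So failure has probability at most $q^{-\kappa L_k/2}$.

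Since $L_k$ grows linearly in $k$, one choice of $q$ makes the expected number of failures less than 1 for all $k\ge k_1$. Now fix the $O(m^2)$ variables one at a time, never increasing the conditional expectation [ES]. Each conditional failure probability is zero or a power of $q$, read off from the components. At the end no test fails.

All lists used have $O(m^{30})$ entries, each of length polynomial in $k$. The operations are listing, comparison, matrix arithmetic, finding connected components, and exact rational arithmetic. So the running time is polynomial of absolute degree. The fixed data affect only the implied constant. ∎

The *colour* of a non-$\tau$ edge has one component for each channel. If its $c$-variable is $(k,c,\ell,\omega)$, the $c$-component consists of:

* the value $\chi(k,c,\ell,\omega)$;
* whether $\ell=0$;
* the set of $a\in A$ such that the $a$-edge starting at $y_k(\ell)$ lies in $\omega$.

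There are finitely many colours. Encode them by strings of $K$ bits. We have:

**(M)** *The letter and colour of an edge determine whether its initial vertex is marked.*

Indeed, a channel with $j(c)=0$ tells whether $x=0$. If so, both channels with $j(c)=1$ have $\ell=v_1$. By Lemma 6(b), $y=y_k(v_1)$ exactly when the letter of the edge belongs to the sets recorded by both these channels.

**The program.** Now let $\pi$ be a program that, on input $(\pi',m_k)$, carries out this section for the string $\pi'$. It computes the colours of $\Gamma_{k+1}$ and outputs an array for $\Theta_k$. In the initial column of each $o_3$-edge it writes the colour of the corresponding edge of $\Gamma_{k+1}$. Recall that $\mathcal U$ runs this program with $\pi'=\pi$.

By Lemma 7, $\mathcal U$ halts in $O(m_k^{c_1})$ steps, where $c_1$ depends only on $\mathcal U$. We take $R>\max(8,c_1)$. The choices are thus made in the order
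$$\mathcal U,\quad R,\quad\text{the rules},\quad G_0,\quad\rho,\quad\beta,\ k_1,\quad q,\ K,\quad\pi.$$
Finally, choose $k_0\ge k_1$ so that Lemma 2 applies to $M_k=M(m_k,\pi)$ for all $k\ge k_0$.

## 7. The groups G and H

For $k\ge k_0$, let $Y_k$ have vertex set $M_k\times\mathbb Z/m_k\times F_k$, with the edges (3) over all edges of $M_k$. A path labelled by the bottom of a rule relation projects to an occurrence of that rule. The top can therefore be read from the same initial vertex, and it ends at the same vertex. Attach a 2-cell for every such path.

The complex $Y_k$ collapses onto $\Gamma_k$. To see this, undo the derivation of $M_k$. For an edge rule, each new edge is a free face of its own cell. For a vertex rule, the new edges and cells at each new vertex form a fan, arranged along the Hamiltonian path, and this fan collapses.

Form $Y$ from the union of the $Y_k$ by adding the $\tau$-edges of $\Omega$ between them. Also add one transfer cell for each edge of $\Gamma_{k+1}$, with that edge in its top. Its bottom runs between two marked vertices of $Y_k$, by Lemma 2(c), equation (4) and $\xi(U)=0$.

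Thus $Y_{k+1}$ is joined to $Y_k$ by the mapping cylinder of a map $\Gamma_{k+1}\to Y_k$. Hence $\Gamma_{k_0}\hookrightarrow Y$ is a homotopy equivalence. In particular $Y$ has finitely many components, each with finitely generated free fundamental group. Fix an infinite component $Y^\circ$, a base vertex in $\Gamma_{k_0}\cap Y^\circ$, and the universal cover $\widetilde Y$ of $Y^\circ$.

**Lemma 8.** *The map $\widetilde Y\to\widetilde X_0$ is injective on 1-skeleta.*

*Proof.* We add the transfer cells missing at unmarked vertices. Let $\overline M_k$ be $M_k$ with every edge replaced by its copies. The transfer bottoms define a map $f_k:\Gamma_{k+1}\to\overline M_k$.

We construct finite covers $\widehat Y_k\to Y_k$, each containing a copy of $Y_k$, starting with $\widehat Y_{k_0}=Y_{k_0}$. The 1-skeleton of $\widehat Y_k$ covers $\overline M_k$. Pull this cover back by $f_k$. We obtain a finite cover $\widehat\Gamma\to\Gamma_{k+1}$, with a section given by the marked vertices, and a map $\widehat\Gamma\to\widehat Y_k$. Since $Y_{k+1}$ collapses to $\Gamma_{k+1}$, the cover extends to a cover $\widehat Y_{k+1}$. Attach it along the mapping cylinder of $\widehat\Gamma\to\widehat Y_k$.

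The union $Y^+$ contains $Y$, and this inclusion is a homotopy equivalence. The 1-skeleton of $Y^+$ is folded.

A path in $Y^+$ reading one sixth of a relator contains a block. That block lies in some $\widehat Y_k$, so the associated word $u$ can be read in $M_k$. The block therefore extends to the whole bottom, and in $Y^+$ every such bottom carries its cell. So $Y^+$ is full over $X_0$. Apply Lemma 1(a). ∎

The 1-skeleton of $Y$ is a subgraph of $\Omega$. Each non-$\tau$ edge thus has a letter and a colour, and it also has a memory inherited from $M_k$.

**Define $G$** to be generated by $\tau$ and the triples (letter, memory, colour) that occur in $Y$. Its relators are the boundary labels of the cells of $Y$. This is a finite presentation. Let $X$ be its complex.

**Lemma 9.** *This presentation is C′(1/6) without proper powers, and $Y$ is full over $X$.*

*Proof.* Consider a path in $Y$ whose letters spell a bottom. Any one block traverses every edge of the underlying path $u$, so it determines all memories on the bottom. The $c$-variable is constant on each $c$-class, by Lemma 4(4) and the definition of walls. By Lemma 4(1), one block therefore determines all colours on the bottom too.

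If the path is the bottom of a cell, these data determine the top. For a rule relation this follows from Lemma 2(b) and the classes. For a transfer relation, the top colour is the memory of the $o_3$-edge, and the top memory is empty.

Now suppose that one sixth of a coloured relator also occurs in a coloured relator. By Lemma 3 both occurrences lie over the same uncoloured relator, in the same position. They agree on a block, so the coloured relators are equal. This proves C′(1/6). Lemma 3 also excludes proper powers.

Finally, suppose a path in $Y$ reads one sixth of a coloured relator. It contains a block, which extends to a bottom carrying that relator's colours and memories. For a rule relation the cell is present by construction. For a transfer relation, the first letter of the bottom is positive, so (M) shows that the bottom starts at a marked vertex. Hence the cell is present in this case too. It has the required label, and it contains the path because $Y$ is folded. ∎

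So $G$ is torsion-free and hyperbolic. By Lemma 1, **$H=\pi_1Y^\circ$** is a finitely generated free subgroup of $G$. We identify the 1-skeleton of $\widetilde Y$ with a convex subgraph of the Cayley graph of $G$, in which the lifts of the base vertex are the elements of $H$.

## 8. Proofs of the theorems

**Proposition 10.** *Let $g\notin H$, and let $\gamma$ be a geodesic in $\widetilde Y\cap g\widetilde Y$. If $\gamma$ and $g^{-1}\gamma$ start in generations at most $k$, then $|\gamma|<10L_{k+1}$.*

*Proof.* Project $\gamma$ and $g^{-1}\gamma$ to paths $p$ and $p'$ in $Y$. They have the same letters and colours. Their corresponding vertices are distinct, because $g\notin H$. Their generations differ by a constant, so by symmetry we may assume that $p'$ is never in a later generation than $p$. Suppose, after shortening, that $|\gamma|=10L_{k+1}$.

*Step 1: for some $j$, a subpath of $p$ of length $L_j$ stays in generations $j-1,j,j+1$ and has at least $L_j/5$ edges in $Y_j$.*

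If $p$ visits three generations, it crosses some $Y_j$ between $\Gamma_j$ and a root. By Lemma 2(d) it then has $m_j-1\ge L_j$ consecutive edges in $Y_j$.

Otherwise, since no two $\tau$-edges are adjacent, at least $(|\gamma|-1)/4$ of its edges lie in one $Y_j$ with $j\le k+1$. Cover $p$ by at most $|\gamma|/L_j+1$ subpaths of length $L_j$. One of them is as required.

Restrict $p$ and $p'$ to this interval.

*Step 2: at each position where $p$ is in $Y_j$, the variables of $p$ and $p'$ differ in at least two channels.*

If the generations differ, all channels differ. If the generations agree but the initial coordinates $(v,x)$ of the two edges differ, then some level differs, and two channels record it. Otherwise the coordinates $y$ differ, and Lemma 6(b) gives $N-1\ge2$ such channels.

*Step 3: the two paths give a failed test.*

By Step 2 there are two channels that both differ on a set $E$ of at least $L_j/(5N^2)$ of these positions. Map $p$ to $\Lambda_{n_{j-1}}\backslash\widetilde X_0$ and lift it to $\widetilde X_0$. The lift is embedded, by Lemma 8.

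By Lemma 5(b), in one of the two channels the edges at positions in $E$ meet at least $\kappa L_j$ distinct walls. By Lemma 6(a) these walls lie in distinct $\Lambda_{n_{j-1}}$-orbits, and hence in distinct $\Lambda_{n_j}$-orbits. So the $j$-traces of $p$ and $p'$ in this channel form a test. The paths have equal colours, so $\chi$ fails this test. This contradicts Lemma 7. ∎

By Lemma 2(d) and convexity, a vertex of $\widetilde Y$ in generation $k>k_0$ is at distance at least $2^{k-1}-1$ from $H$. Proposition 10 therefore gives a constant $C_2$ such that:

**(★)** *If $g\notin H$, every geodesic in $\widetilde Y\cap g\widetilde Y$ that starts within $t$ of both $H$ and $gH$ has length at most $C_2\log(t+2)$.*

### Proof of Theorem A

Let triangles in $G$ be $\delta$-slim.

*The estimate (1).* Take two points of $H^{+\Delta}\cap(gH)^{+\Delta}$ at distance $2\Delta+D$, with $D$ large. By convexity, the part of a geodesic between them that is farther than $\Delta+2\delta$ from both ends lies within $2\delta$ of both $\widetilde Y$ and $g\widetilde Y$.

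We obtain $x,y\in\widetilde Y$ at bounded distance from $g\widetilde Y$, with $d(x,y)=D+O(1)$. The point $x$ is within $2\Delta+O(1)$ of both $H$ and $gH$. Lemma 1(b) and (★) give
$$D\le C_3\log(2\Delta+D+C_3)$$
for a uniform $C_3$. Hence $D=O(\log(\Delta+2))$.

*Malnormality.* For $g\notin H$, the subgroup $H\cap gHg^{-1}$ lies in $H\cap(gH)^{+|g|}$. It is finite by (1), and so it is trivial.

*Failure of quasiconvexity.* The component $Y^\circ$ meets $\Gamma_k$ for arbitrarily large $k$. Take an edge of $\Gamma_k\cap Y^\circ$, with letter $a$, and let $a'$ be another copy of the same label. Some power of $aa'^{-1}$ labels a closed path in $\Gamma_k\cap Y^\circ$.

By Lemma 3, no four consecutive letters of this periodic word occur in a relator. The closed path is therefore full, and it lifts to a geodesic line in $\widetilde Y$. This line lies in a bounded neighbourhood of $H$, so its points lie within $2\delta$ of geodesics with endpoints in $H$. But its distance from $H$ is at least $2^{k-1}-1$. Since $k$ is arbitrarily large, $H$ is not quasiconvex. ∎

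### Proof of Theorem B

Suppose $H$ is $\sigma$-quasiconvex. A vertex lies in $\operatorname{hull}(gH)$ only if $gH$ meets its $\sigma$-ball. So $\operatorname{ov}_n=0$ once $n$ exceeds the size of that ball.

Suppose $H$ is not quasiconvex. For each integer $t$, follow a geodesic between points of $H$ until it first reaches distance $t$ from $H$. On this segment choose vertices $v_i$ with $d(v_i,H)=i$ for $\ell\le i\le t$. Each is preceded by $\ell$ edges.

Let $\lambda$ be the valence of the Cayley graph. If $t-\ell\ge n\lambda^\ell$, then $n$ of these segments have the same label. Their translates by the corresponding $v_i^{-1}$ coincide. The cosets $v_i^{-1}H$ are distinct, since they lie at different distances from 1. Hence $\operatorname{ov}_n(t)\ge\ell$. It follows that
$$\liminf_{t\to\infty}\frac{\operatorname{ov}_n(t)}{\log t}>0\qquad\text{for every }n.$$

For the subgroup of Theorem A we have $\operatorname{hull}(H)\subset\widetilde Y$. So (★) gives $\operatorname{ov}_2(t)=O(\log t)$. ∎
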